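\documentclass[aps,prl,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newcommand{\Sz}{S^{\mathrm z}}
\newcommand{\Sx}{S^{\mathrm x}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Av}{\mathrm{Av}_\alpha}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Many-Body Localization in a Disordered Spin Chain\\ without a Level-Spacing Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many-body localization in the disordered Ising chain has been derived from an unproved lower bound on level spacings. We prove a weighted version of that bound. With it, a logarithmic light cone of large enough rate implies quasi-local integrals of motion, clustering in every eigenstate, and absence of energy transport. If the cone holds with sufficiently high probability, the eigenstate magnetization is $1-c_0\gamma+o(\gamma)$, where $\gamma$ is the transverse field strength and $c_0$ is explicit. For couplings with a heavy tail of weak links we prove the light cone as well, so localization holds at all energies with no unproved hypothesis. For bounded densities the light cone remains an assumption.
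\end{abstract}

\maketitle

Can an interacting disordered system stay localized at all energies, for all time, and in arbitrarily large volume? The question goes back to Anderson \cite{Anderson}. Perturbation theory \cite{Gornyi,Basko} and numerics \cite{Pal} suggest that it can, and the resulting many-body localization (MBL) is attributed to quasi-local integrals of motion \cite{Serbyn,Huse}. Against this stands the possibility that rare thermal regions grow without bound \cite{Avalanche}. A recent account is given in \cite{Huveneers}.

The principal mathematical result is due to Imbrie \cite{ImbriePRL,ImbrieJSP}. It concerns an Ising chain with a small transverse field $\gamma$, and it assumes limited level attraction (LLA): for some $\nu>0$ and $C<\infty$, a box of $n$ sites has two levels within $\delta$ of each other with probability at most $\delta^\nu C^n$. The conclusions are that spins have mean eigenstate polarization $1-O(\gamma^\kappa)$ for some $\kappa>0$, and that eigenstate correlations decay exponentially with high probability. LLA is still unproved. Without it, De Roeck, Giacomin, Huveneers, and Pro\'sniak \cite{DGHP} obtain a quasi-local diagonalization with probability at least $\exp(-\gamma^cn)$, which implies subdiffusion but not MBL. Other unconditional results treat free fermions \cite{Hamza}, fixed energy intervals \cite{ElgartKlein}, or couplings that decay away from a central region \cite{Sun}.

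In this Letter we replace LLA by a spectral inequality that can be proved. This reduces MBL to a propagation bound, which we verify for a class of couplings with heavy tails. The model is that of \cite{ImbriePRL}. On $\Lambda=[-K,K']\cap\mathbb Z$, with $K,K'\ge1$, let
\begin{equation}\label{H}
H=\sum_{i\in\Lambda}\big(h_i\Sz_i+\gamma_i\Sx_i\big)+\sum_{i=-K-1}^{K'}J_i\Sz_i\Sz_{i+1}.
\end{equation}
The $S_i$ are Pauli matrices, $\Sz_i=1$ outside $\Lambda$, and $\gamma_i=\gamma\Gamma_i$ with $0<\gamma\le1$. The variables $h_i,\Gamma_i,J_i$ are independent, with values in $[-1,1]$. The density of $h_i$ is at most $\rho$, and the densities of $\Gamma_i$ and $J_i$ at $u$ are at most $\rho/u^2$. We call such laws \emph{admissible}. They include the bounded densities of \cite{ImbriePRL,ImbrieJSP}. From now on, $C$ denotes constants that depend only on $\rho$.

We refer to $\Sz_i$, $\gamma_i\Sx_i$, and $J_i\Sz_i\Sz_{i+1}$ as the \emph{terms at $i$}. Write $H=\sum_iH_i$, where $H_i=h_i\Sz_i+\gamma_i\Sx_i+J_i\Sz_i\Sz_{i+1}$, with the left boundary field included in $H_{-K}$. For an interval $B\subset\Lambda$, let $H_B$ be the part of (\ref{H}) that acts only on spins in $B$. Its spectrum is almost surely simple, since the discriminant is a polynomial in the couplings that is nonzero for $\Gamma=J=0$ and generic $h$.

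Put $A(t)=e^{itH}Ae^{-itH}$. Let $\bar A$ be the infinite-time average of $A(t)$, that is, the diagonal part of $A$ in the eigenbasis of $H$. For $A$ located at $i$, let $\bar A^{(r)}$ be the same average for the Hamiltonian of the box $B_r=[i-r,i+r]\cap\Lambda$. It acts only on $B_r$. Finally, for $r\ge2$ let $\lambda_i(r)$ be the least $\lambda$ such that
\begin{equation}\label{leak}
\|[A(t),\mathcal O]\|\le\lambda\,(1+|t|)\,\|A\|\,\|\mathcal O\|
\end{equation}
for all $t$, all $A$ acting on $\{i,i+1\}$, and all $\mathcal O$ acting either on the sites $j\ge i+r$ or on the sites $j\le i-r$. A logarithmic light cone is the following property.

\medskip\noindent
\textbf{Assumption LLC}$(\mu,p)$. \textit{For all $\Lambda$, $i$, and $r\ge2$,
\begin{equation}\label{LLC}
P\big(\lambda_i(r)>e^{-\mu r}\big)\le p(r),
\end{equation}
where $\pi(r)\equiv\sum_{s\ge r}s\,p(s)$ is finite.}
\medskip

We write $\langle\cdot\rangle_\alpha$ for the expectation in the eigenstate $\alpha$, $\Av$ for the uniform average over $\alpha$, and $\langle A;\mathcal O\rangle_\alpha=\langle A\mathcal O\rangle_\alpha-\langle A\rangle_\alpha\langle\mathcal O\rangle_\alpha$. With $f$ the density of $h_0$, set
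\begin{equation}\label{c0}
c_0=\tfrac12\,\E|\Gamma_0|\sum_{\sigma,\sigma'=\pm1}\E f(\sigma J_{-1}+\sigma'J_0).
\end{equation}

\begin{theorem}\label{thm:main}
Let the law be admissible, and assume \textbf{LLC}$(\mu,p)$ with $\mu\ge14$. Let $A$ be $H_i$ or a term at $i$, let $r\ge2$, and put $q(r)=C[\pi(r)+e^{-\mu r/20}]$. The following hold uniformly in $\Lambda$.

(a) With probability at least $1-q(r)$,
\begin{equation}\label{a}
\|\bar A-\bar A^{(r)}\|\le e^{-\mu r/20}.
\end{equation}

(b) With probability at least $1-q(r)$, every operator $\mathcal O$ acting on the sites $|j-i|>18r$ satisfies
\begin{equation}\label{b}
\max_\alpha|\langle A;\mathcal O\rangle_\alpha|\le e^{-\mu r/20}\|\mathcal O\|.
\end{equation}

(c) The energy $H_+=\sum_{j\ge i}H_j$ satisfies
\begin{equation}\label{c}
\E\sup_t\|H_+(t)-H_+\|\le C[1+\pi(2)].
\end{equation}

(d) $\E\,\Av\langle\Sz_0\rangle_\alpha^2\ge c$, where $c>0$ depends only on $\rho$ and $\pi(2)$.

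(e) Let $r_\gamma=\lfloor(\log\gamma)^2/2000\rfloor$. As $\gamma\to0$,
\begin{align}
\E\min_\alpha|\langle\Sz_0\rangle_\alpha|&\ge1-C\gamma-C\pi(r_\gamma),\label{e1}\\
\E\,\Av|\langle\Sz_0\rangle_\alpha|&=1-c_0\gamma+o(\gamma)+O(\pi(r_\gamma)).\label{e2}
\end{align}
\end{theorem}

For the following laws nothing needs to be assumed.

\begin{theorem}\label{thm:weak}
Let the law be admissible. Suppose that for some $b>0$ and $0<a<1$,
\begin{equation}\label{tail}
P\big(\min(|\Gamma_k|,|J_k|)\le e^{-x}\big)\ge b\,x^{-a}
\end{equation}
for all $k$ and all $x\ge1$. Then for every $\mu\ge14$ and every $\gamma\le1$, \textbf{LLC}$(\mu,p)$ holds with
\begin{equation}\label{pweak}
p(r)=2\exp\big[-b(r-2)(\mu r+2)^{-a}\big].
\end{equation}
Hence (a)--(e) hold unconditionally. If $a<\frac12$, then $\pi(r_\gamma)=o(\gamma)$.
\end{theorem}

An example is $J_k=\pm e^{-d_k}$, where the distances $d_k\ge0$ have a bounded density and a L\'evy tail $x^{-a}$. All couplings are then nonzero. Since $b$ may be small, any admissible law is brought into this class by redrawing an arbitrarily small fraction of the bonds. To our knowledge, Theorem~\ref{thm:weak} is the first unconditional proof of localization at all energies for an interacting chain with independent, identically distributed, nonzero couplings. It is a many-body counterpart of one-particle localization by high barriers \cite{SimonSpencer,KMP}. Weak links and heavy-tailed fields were used to slow down propagation in \cite{BEGG,Baldwin}.

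Let us compare the conclusions with those of \cite{ImbriePRL}. When $\pi(r_\gamma)=O(\gamma)$, (\ref{e1}) gives the exponent $\kappa=1$ for any weighting of the eigenstates. Parts (c) and (d) give bounded energy transfer and persistent memory without any smallness of $\gamma$. In (b), one operator is arbitrary and need not be local, but the other must be a term or a local energy; Ref.~\cite{ImbriePRL} allows any two local operators. We do not construct a quasi-local diagonalizing unitary.

The operators $\bar H_j$ commute with each other and add up to $H$. Their quasi-locality is the definition of full MBL proposed by Kim, Chandran, and Abanin \cite{KCA}, following \cite{Chandran}, and they showed that it implies a logarithmic light cone. The converse is posed as an open problem in \cite{Toniolo}; see \cite{NR} for a converse that assumes a commutator bound uniform in time. Part (a) proves the converse for (\ref{H}) when the rate is large. We expect that the construction of \cite{ImbrieJSP} yields LLC from LLA. The bound is not stated there in this form, and we do not use that implication.

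The spectral input is contained in the next result, which needs neither LLA nor LLC.

\begin{theorem}\label{thm:levels}
Let the law be admissible, let $B$ have $n$ sites, and let $V$ be a term of $H_B$. In the eigenbasis of $H_B$, with $\Delta_{\alpha\beta}=|E_\alpha-E_\beta|$,
\begin{gather}
\E\sum_{\alpha\ne\beta}\frac{|V_{\alpha\beta}|^2}{\Delta_{\alpha\beta}}\le\tfrac12\rho\,4^n,\label{off}\\
\E\sum_{\alpha<\beta}\one_{\{\Delta_{\alpha\beta}<\delta\}}(V_{\alpha\alpha}-V_{\beta\beta})^2\le6\rho\,8^n\delta.\label{diag}
\end{gather}
Moreover, uniformly in $\Lambda$,
\begin{equation}\label{upper}
\E\,\Av|\langle\Sz_0\rangle_\alpha|\le1-c_0\gamma+o(\gamma).
\end{equation}
\end{theorem}

By (\ref{upper}), no exponent $\kappa>1$ is possible when $c_0>0$. The other two bounds prove LLA for all pairs of levels that some term can detect. Call a pair with $\Delta_{\alpha\beta}<\delta$ \emph{hidden} if $|V_{\alpha\beta}|$ and $|V_{\alpha\alpha}-V_{\beta\beta}|$ are at most $\delta^{1/3}$ for each of the $3n$ terms. By Markov's inequality, a pair with $\Delta_{\alpha\beta}<\delta$ that is not hidden occurs with probability at most $21\rho n8^n\delta^{1/3}$. So in Imbrie's theorem it suffices to assume LLA for hidden pairs. In Theorem~\ref{thm:main}, hidden pairs are allowed to exist.

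\textit{Proof of Theorems \ref{thm:main}--\ref{thm:levels}.} We compare time averages in a growing sequence of boxes. The light cone lets us change the box at a fixed averaging time, and (\ref{off}) lets us change the averaging time in a fixed box.

\textit{Level repulsion.} Let $M,V$ be Hermitian $N\times N$ matrices with $\|V\|\le1$. Suppose that $M+sV$ has simple eigenvalues $E_1<\dots<E_N$ for all but finitely many real $s$. Let $F_k(s)$ be the sum of the $k$ largest eigenvalues. It is the maximum of $\mathrm{Tr}\,P(M+sV)$ over projections $P$ of rank $k$ \cite{Fan}. Hence $F_k$ is convex, $|F_k'|\le N$, and $F_N$ is affine. Therefore
\[
F=\sum_\alpha(2\alpha-N-1)E_\alpha=2\sum_{k<N}F_k-(N-1)F_N
\]
is convex. Since $|E_\alpha'|\le1$, we have $|F'|\le N^2/2$, and so $\int F''ds\le N^2$. Second-order perturbation theory gives
\[
F''=4\sum_{\alpha<\beta}(\beta-\alpha)\frac{|V_{\alpha\beta}|^2}{E_\beta-E_\alpha}
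\]
wherever the spectrum is simple. It follows that
\begin{equation}\label{int1}
\int_{\mathbb R}ds\sum_{\alpha\ne\beta}\frac{|V_{\alpha\beta}|^2}{\Delta_{\alpha\beta}}\le\frac{N^2}{2}.
\end{equation}

For $\alpha<\beta$, the gap $\Delta=E_\beta-E_\alpha$ is a signed sum of four of the $F_k$. Thus $\Delta'=V_{\beta\beta}-V_{\alpha\alpha}$ has total variation at most $8N$, and $|\Delta'|\le2$. Integration by parts gives
\begin{equation}\label{int2}
\int\one_{\{\Delta<\delta\}}(\Delta')^2ds=\int[\min(\Delta,\delta)]'\,\Delta'\,ds\le12N\delta.
\end{equation}

Now take $N=2^n$, let $s$ be one of $h_i,\gamma_i,J_i$, and condition on the other variables. Almost surely the discriminant is a nonzero polynomial in $s$, so (\ref{int1}) and (\ref{int2}) apply. If $s=h_i$, the density of $s$ is at most $\rho$. In the other two cases it is at most $\rho/s^2$, and the factor $s$ included in the term cancels the denominator. This proves (\ref{off}) and (\ref{diag}). The use of first-order variations to control close levels also appears in the one-particle work \cite{DE}.

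\textit{Time averages.} Let $A$ be as in Theorem~\ref{thm:main}, so that $\|A\|\le4$. Let $\Phi_TA$ be the average of $A(t)$ over a centered Gaussian time $t$ of variance $T^2\ge1$. Let $\Phi^{(s)}_TA$ be the same average for $H_{B_s}$, where $s\ge2$ now denotes a radius. This operation multiplies $A_{\alpha\beta}$ by $\exp(-T^2\Delta_{\alpha\beta}^2/2)$. Bounding the operator norm by the Hilbert--Schmidt norm on $B_s$, we find
\[
\|\Phi^{(s)}_TA-\bar A^{(s)}\|^2\le\frac1T\sum_{\alpha\ne\beta}\frac{|A_{\alpha\beta}|^2}{\Delta_{\alpha\beta}}.
\]
Each $H_i$ is a combination of three terms with bounded coefficients, and $|B_s|\le2s+1$. So (\ref{off}) yields
\begin{equation}\label{freq}
\E\|\Phi^{(s)}_TA-\bar A^{(s)}\|\le C4^sT^{-1/2}.
\end{equation}

At most two bonds join $B_s$ to the rest of $\Lambda$. If $W$ is their sum, the evolutions of $A$ under $H$ and $H_{B_s}$ differ in norm by at most $|\int_0^t\|[W,A(t')]\|dt'|$. Each bond is an allowed $\mathcal O$ in (\ref{leak}), so
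\begin{equation}\label{space}
\|\Phi_TA-\Phi^{(s)}_TA\|\le C\lambda_i(s)T^2.
\end{equation}

\textit{Multi-scale iteration.} Let $0<\epsilon\le1$ and choose $T=\epsilon^{-2/5}$. Since $\lambda_i(s+1)\le\lambda_i(s)$, we may combine (\ref{freq}) and (\ref{space}) at either radius $s'=s$ or $s'=s+1$:
\begin{equation}\label{one}
\E\,\one_{\{\lambda_i(s)\le\epsilon\}}\|\Phi_TA-\bar A^{(s')}\|\le C4^s\epsilon^{1/5}.
\end{equation}
The triangle inequality then gives the basic step,
\begin{equation}\label{step}
\E\,\one_{\{\lambda_i(s)\le\epsilon\}}\|\bar A^{(s+1)}-\bar A^{(s)}\|\le C4^s\epsilon^{1/5}.
\end{equation}

Let $\mathcal E_i(r)$ be the event that $\lambda_i(s)\le e^{-\mu s}$ for all $s\ge r$. For $\mu\ge14$ we have $4^se^{-\mu s/5}\le e^{-\mu s/10}$. Also $\bar A^{(s)}=\bar A$ once $B_s=\Lambda$. Summing (\ref{step}) over $s\ge r$, we obtain
\begin{equation}\label{good}
\E\,\one_{\mathcal E_i(r)}\|\bar A-\bar A^{(r)}\|\le Ce^{-\mu r/10}.
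\end{equation}
Markov's inequality and (\ref{LLC}) now give (a). Including the complementary event, we also have
\begin{equation}\label{mean}
\E\|\bar A-\bar A^{(r)}\|\le Ce^{-\mu r/10}+C\sum_{s\ge r}p(s).
\end{equation}

\textit{Correlations.} Label the sites so that $i=0$. Put $r_j=\max(6r,\lfloor|j|/2\rfloor)$, and let $\mathcal E$ be the intersection of $\mathcal E_0(r)$ and all the $\mathcal E_j(r_j)$. At most $4s+3$ sites have $r_j\le s$, so $P(\mathcal E^{\mathrm c})\le7\pi(r)$. Define
\[
\eta=\sum_j\|\bar H_j-\bar H_j^{(r_j)}\|,\qquad Q=\sum_{|j|\le12r}\bar H_j.
\]
By (\ref{good}), $\E\,\one_{\mathcal E}\,\eta\le Cre^{-3\mu r/5}$.

For $|j|\le12r$, the operator $\bar H_j^{(r_j)}$ acts in $[-18r,18r]$ and commutes with $\mathcal O$. For all other $j$ it commutes with $A$. Since $\sum_j\bar H_j=H$,
\[
\|[Q,\mathcal O]\|\le2\eta\|\mathcal O\|,\qquad\|[H-Q,A]\|\le2\eta\|A\|.
\]
Also $Q$ commutes with $H-Q$. Thus conjugation by $e^{itQ}$ fixes $\mathcal O$ and sends $A$ to $A(t)$, up to errors $2\eta|t|\|\mathcal O\|$ and $2\eta|t|\|A\|$, respectively. Every eigenstate of $H$ is an eigenstate of $Q$, so
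\[
|\langle A\mathcal O\rangle_\alpha-\langle A(t)\mathcal O\rangle_\alpha|\le C\eta|t|\,\|\mathcal O\|.
\]
We average over $t$, as in other Gaussian-filter proofs of clustering \cite{Friesdorf}, and use $\langle\bar A\mathcal O\rangle_\alpha=\langle A\rangle_\alpha\langle\mathcal O\rangle_\alpha$. The result is
\[
|\langle A;\mathcal O\rangle_\alpha|\le\big(C\eta T+\|\Phi_TA-\bar A\|\big)\|\mathcal O\|.
\]
The factor in parentheses does not depend on $\alpha$ or $\mathcal O$. Take $T=e^{2\mu r/5}$. By (\ref{one}), (\ref{good}), and the bound on $\eta$, its expectation on $\mathcal E$ is at most $Ce^{-\mu r/10}$. Markov's inequality gives (b).

\textit{Transport and memory.} Again let $i=0$, and put
\[
R=\sum_{j\ge0}(H_j-\bar H_j)=-\sum_{j<0}(H_j-\bar H_j).
\]
Since $H_+-R$ is conserved, $\|H_+(t)-H_+\|\le2\|R\|$. Let $\Pi$ be the normalized partial trace over the sites $j<0$, tensored with the identity there. It is a contraction. For $j\ge2$ it fixes $H_j-\bar H_j^{(j)}$. For $j\le-3$ it annihilates $H_j-\bar H_j^{(|j|-1)}$, which is traceless and acts on negative sites. We use the first formula for $R$ in $(1-\Pi)R$ and the second in $\Pi R$. This gives
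\[
\E\|R\|\le C+3\sum_{r\ge2}\sup_j\E\|\bar H_j-\bar H_j^{(r)}\|,
\]
and (c) follows from (\ref{mean}).

In the rest of the proof $Z=\Sz_0$. Let $\mathrm{tr}$ be the normalized trace, and let $\|\cdot\|_1$, $\|\cdot\|_2$ be the associated norms. We have
\[
\mathrm{tr}(\bar Z^{(r)}H_{B_r})=\mathrm{tr}(ZH_{B_r})=h_0,\qquad\|H_{B_r}\|_2^2\le12r.
\]
As $\E|h_0|\ge1/(4\rho)$, the Cauchy--Schwarz inequality and (\ref{mean}) imply
\[
\E\|\bar Z\|_2\ge\frac1{4\rho\sqrt{12r}}-Ce^{-\mu r/10}-\frac{C\pi(2)}r.
\]
The right side is positive for a suitable $r$. Since $\Av\langle Z\rangle_\alpha^2=\|\bar Z\|_2^2$, this proves (d).

\textit{Nonresonant barriers.} For (e) we need a light cone at short distances, which we prove for all admissible laws. Let $\gamma$ be small, and let
\[
2\le\ell\le\ell_\gamma\equiv\lfloor\tfrac1{40}\log(1/\gamma)\rfloor.
\]
Consider an interval $I$ of $3\ell$ sites whose two neighbors lie in $\Lambda$, and relabel it as $\{1,\dots,3\ell\}$. Let $G$ be the part of (\ref{H}) that involves at least one site of $I$. It commutes with $\Sz_0$ and $\Sz_{3\ell+1}$. Write $G(z)$ for $G$ with each $\gamma_j$ replaced by a complex number $z_j$.

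Call $I$ nonresonant if, for each value of the two neighboring spins, the $2^{3\ell}$ diagonal entries of $G(0)$ are at least $\gamma^{1/4}$ apart. Each difference contains some $\pm2h_j$. Hence, conditionally on the $J_j$, the interval is resonant with probability at most $2\rho\,64^\ell\gamma^{1/4}\le\gamma^{1/8}$. We claim that for nonresonant $I$,
\begin{equation}\label{barrier}
\|[A(t),\mathcal O]\|\le\gamma^{\ell/3}(1+|t|)\|A\|\,\|\mathcal O\|
\end{equation}
whenever $A$ and $\mathcal O$ act on opposite sides of $I$.

On the polydisc $|z_j|\le\gamma^{1/2}$ we have $\|G(z)-G(0)\|\le3\ell\gamma^{1/2}$. Fix the neighboring spins, and draw a circle of radius $\gamma^{1/4}/2$ about the level of each basis vector $e_\sigma$. The corresponding Riesz projection $P_\sigma(z)$ is analytic and lies within $12\ell\gamma^{1/4}$ of $P_\sigma(0)$. Since $G(z)$ is symmetric, the vectors $P_\sigma e_\sigma/(e_\sigma^{\mathsf T}P_\sigma e_\sigma)^{1/2}$ are the columns of an analytic matrix $U(z)$ with
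\[
U^{\mathsf T}U=1,\qquad\|U-1\|\le C\ell\,2^{3\ell/2}\gamma^{1/4}\le1.
\]
The matrix $D(z)=U^{-1}G(z)U$ is diagonal, with $\|D\|\le C\ell$. Orthogonality, analyticity, and $U(0)=1$ determine this diagonalization uniquely. We regard $U$ as an operator on the chain that commutes with $\Sz_0$ and $\Sz_{3\ell+1}$.

If $z_k=0$, the spin at $k$ is conserved and cuts $I$ in two. By uniqueness, $U=U'U''$ and $D=D'+D''$. The primed operators act on sites $j\le k$ and depend only on the $z_j$ with $j<k$. The doubly primed ones act on sites $j\ge k$ and depend only on the $z_j$ with $j>k$. All four commute with $\Sz_k$.

We combine this with the Schwarz lemma. Suppose that an analytic function $\Psi$ on the polydisc vanishes on $\ell$ of the hyperplanes $z_k=0$. Then at the physical point $z_j=\gamma_j$,
\begin{equation}\label{schwarz}
\|\Psi\|\le\gamma^{\ell/2}\sup\|\Psi\|.
\end{equation}

First let $A$ act on sites $j\le0$, and take
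\[
\Psi=U^{-1}AU-(U^{-1}AU)|_{z_\ell=0}.
\]
This vanishes if $z_k=0$ for some $1\le k\le\ell$. So $U^{-1}AU$ is within $8\gamma^{\ell/2}\|A\|$ of an operator on the sites $j\le\ell$. Likewise, an operator to the right of $I$ is carried close to one on the sites $j>2\ell$. Next take
\[
\Psi=D-D|_{z_{\ell+1}=0}-D|_{z_{2\ell}=0}+D|_{z_{\ell+1}=z_{2\ell}=0}.
\]
This vanishes if $z_k=0$ for some $\ell<k\le2\ell$. So $D$ is within $C\ell\gamma^{\ell/2}$ of the sum of a diagonal operator on the sites $j\le2\ell$ and one on the sites $j>\ell$.

Let $\mathcal A_L$ be the algebra generated by all operators on $j\le\ell$ and the diagonal operators on $\ell<j\le2\ell$. Define $\mathcal A_R$ in the same way, with $j>2\ell$ in place of $j\le\ell$. These algebras commute. The only parts of $H-G$ that can fail to commute with $U$ are $\gamma_0\Sx_0$ and $\gamma_{3\ell+1}\Sx_{3\ell+1}$. At the physical point $U$ is unitary, and we have shown that
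\[
\|U^{-1}HU-H_L-H_R\|\le C\ell\gamma^{\ell/2}
\]
for some Hermitian $H_L\in\mathcal A_L$ and $H_R\in\mathcal A_R$. The evolution under $H_L+H_R$ preserves each algebra. Duhamel's formula therefore gives (\ref{barrier}) with $C\ell\gamma^{\ell/2}\le\gamma^{\ell/3}$ as the prefactor.

Return to the original labels. For $s\ge160$ put $\ell(s)=\min(\lfloor s/80\rfloor,\ell_\gamma)$. There is room for $24$ disjoint intervals of $3\ell(s)$ sites in each of $[2,s-1]$ and $[-s+1,-1]$. Given the $J_j$, they are resonant independently. A side on which $\Lambda$ ends before distance $s$ imposes no condition in (\ref{leak}). Hence
\begin{equation}\label{short}
P\big(\lambda_0(s)>\gamma^{\ell(s)/3}\big)\le2\gamma^3.
\end{equation}

Use $\epsilon=\gamma^{\ell(s)/3}$ in (\ref{step}), for $r_*\le s\le r_\gamma$ with $r_*=6000$. For small $\gamma$, the quantity $4^s\epsilon^{1/5}$ is at most $\gamma^{s/3000}$ when $\ell(s)<\ell_\gamma$. Otherwise it is at most $\exp[-(\log\gamma)^2/1400]$. Summing over $s$ and adding the probabilities (\ref{short}), we get
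\[
\E\|\bar Z^{(r_\gamma)}-\bar Z^{(r_*)}\|\le C\gamma^2.
\]
Under LLC, (\ref{mean}) extends this to
\begin{equation}\label{reduce}
\E\|\bar Z-\bar Z^{(r_*)}\|\le C\gamma^2+C\pi(r_\gamma).
\end{equation}

Without LLC we still have an inequality. The operator $\bar Z$ is the diagonal part of $\Phi_TZ$, so $\|\bar Z\|_1\le\|\Phi_TZ\|_1$. By (\ref{one}) and (\ref{short}) at $s=r_*$,
\begin{equation}\label{reduce2}
\E\|\bar Z\|_1\le\E\|\bar Z^{(r_*)}\|_1+C\gamma^2.
\end{equation}

Now $\min_\alpha|\langle Z\rangle_\alpha|$ is the least singular value of $\bar Z$, and $\Av|\langle Z\rangle_\alpha|=\|\bar Z\|_1$. Both are $1$-Lipschitz in the operator norm. By (\ref{reduce}) and (\ref{reduce2}), it remains to prove (\ref{e1}) and (\ref{e2}), without the $\pi$ terms, for the Hamiltonian of the fixed box $B=B_{r_*}$. Only finitely many such Hamiltonians arise as $\Lambda$ varies.

\textit{Single-flip resonances.} Splitting according to the spin at $0$, we write
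\[
H_B=\begin{pmatrix}M_++h_0&\gamma_0\\ \gamma_0&M_--h_0\end{pmatrix}.
\]
Call $(m_--m_+)/2$ a crossing value when $m_\pm$ are eigenvalues of $M_\pm$. Let $d$ be the distance from $h_0$ to the set of crossing values. The spectra of the two diagonal blocks are $2d$ apart, so any eigenvalue of $H_B$ is at least $d$ away from one of them. For a unit eigenvector $(\psi_+,\psi_-)$, the eigenvalue equation then gives $\min\|\psi_\pm\|\le\gamma/d$. Thus for every $\alpha$,
\begin{equation}\label{dom}
1-|\langle Z\rangle_\alpha|=2\min\|\psi_\pm\|^2\le\min(1,2\gamma^2/d^2).
\end{equation}
The number of crossing values is bounded, so the integral of (\ref{dom}) over $h_0$ is at most $C\gamma$. This proves (\ref{e1}).

To identify the constant, fix all variables except $h_0$. Almost surely $M_+$ and $M_-$ each have simple spectrum at $\gamma=0$. Let $h_*$ be the crossing value at $\gamma=0$ nearest to $h_0$, and put $h_0=h_*+\gamma u$. Then $H_B$ is a diagonal matrix plus $\gamma(uZ+\sum_j\Gamma_j\Sx_j)$. Each degenerate level of the diagonal matrix consists of two configurations with opposite spins at $0$. On such a pair the perturbation acts as $\gamma(u\Sz+\Gamma_0\Sx)$ if the configurations differ only at $0$, and as $\gamma u\Sz$ otherwise. For fixed $u\ne0$, degenerate perturbation theory gives, as $\gamma\to0$,
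\[
\Av\big(1-|\langle Z\rangle_\alpha|\big)\to w(h_*)\Big(1-\frac{|u|}{\sqrt{u^2+\Gamma_0^2}}\Big).
\]
Here $w(h_*)$ is the fraction of the four sign pairs for which $h_*+\sigma J_{-1}+\sigma'J_0=0$. The last factor has integral $2|\Gamma_0|$ over $u$.

The crossing values move by at most $|B|\gamma$ when $\gamma$ is turned on. So (\ref{dom}) is bounded by $C/(1+u^2)$. Since $J_0$ has a density, each $h_*$ with $w(h_*)\ne0$ is almost surely a Lebesgue point of $f$. Dominated convergence, first in $u$ and then in the remaining variables, yields
\[
\gamma^{-1}\E\,\Av\big(1-|\langle Z\rangle_\alpha|\big)\to\E\sum_{h_*}2|\Gamma_0|\,w(h_*)f(h_*)=c_0.
\]
This proves (\ref{e2}) and (\ref{upper}), and completes Theorems~\ref{thm:main} and~\ref{thm:levels}.

\textit{Weak links.} Suppose that $|J_k|\le\epsilon$ or $|\Gamma_k|\le\epsilon$ for some $k\in[i+2,i+r-1]$. Delete the corresponding term from $H$. This changes $A(t)$ by at most $2\epsilon|t|\|A\|$. What remains is a sum of two commuting parts, which share at most the operator $\Sz_k$. Under the new evolution, $A$ stays on the sites $j\le k$ and commutes with every $\mathcal O$ on the sites $j\ge i+r$. Hence (\ref{leak}) holds on the right with $\lambda=4\epsilon$. The same argument applies on the left, with $k\in[i-r+1,i-1]$.

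Take $\epsilon=e^{-\mu r-2}$, so that $4\epsilon<e^{-\mu r}$. Each side offers at least $r-2$ independent trials, and by (\ref{tail}) each succeeds with probability at least $b(\mu r+2)^{-a}$. This gives (\ref{pweak}). For fixed $\mu$ and some $c>0$,
\[
\pi(r_\gamma)=O\big(\exp[-c\,|\log\gamma|^{2(1-a)}]\big),
\]
which is $o(\gamma)$ when $a<\frac12$. Theorem~\ref{thm:weak} is proved.

To summarize, convexity of eigenvalue sums supplies enough level repulsion to pass from a logarithmic light cone to integrals of motion, clustering, and frozen spins, with the sharp dependence on $\gamma$. Under (\ref{tail}), a single weak link on each side at each scale supplies the cone, and MBL follows unconditionally. We have not proved LLC for bounded densities, so the unconditional form of Imbrie's theorem in its original class remains open. In that class many barriers must act in series. To multiply their effects, one would apparently have to control hidden pairs in the regions between them.

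\begin{thebibliography}{99}
\bibitem{Anderson} P.~W. Anderson, Phys. Rev. \textbf{109}, 1492 (1958).
\bibitem{Gornyi} I.~V. Gornyi, A.~D. Mirlin, and D.~G. Polyakov, Phys. Rev. Lett. \textbf{95}, 206603 (2005).
\bibitem{Basko} D.~M. Basko, I.~L. Aleiner, and B.~L. Altshuler, Ann. Phys. (N.Y.) \textbf{321}, 1126 (2006).
\bibitem{Pal} A. Pal and D.~A. Huse, Phys. Rev. B \textbf{82}, 174411 (2010).
\bibitem{Serbyn} M. Serbyn, Z. Papi\'c, and D.~A. Abanin, Phys. Rev. Lett. \textbf{111}, 127201 (2013).
\bibitem{Huse} D.~A. Huse, R. Nandkishore, and V. Oganesyan, Phys. Rev. B \textbf{90}, 174202 (2014).
\bibitem{Avalanche} W. De Roeck and F. Huveneers, Phys. Rev. B \textbf{95}, 155129 (2017).
\bibitem{Huveneers} F. Huveneers, arXiv:2609.39462.
\bibitem{ImbriePRL} J.~Z. Imbrie, Phys. Rev. Lett. \textbf{117}, 027201 (2016).
\bibitem{ImbrieJSP} J.~Z. Imbrie, J. Stat. Phys. \textbf{163}, 998 (2016).
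\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers, and O. Pro\'sniak, arXiv:2408.04338.
\bibitem{Hamza} E. Hamza, R. Sims, and G. Stolz, Commun. Math. Phys. \textbf{315}, 215 (2012).
\bibitem{ElgartKlein} A. Elgart and A. Klein, arXiv:2602.01441.
\bibitem{Sun} W. De Roeck and A. Hannani, \textit{Many-body localization and Poisson statistics in the quantum sun model}, preprint (2025).
\bibitem{SimonSpencer} B. Simon and T. Spencer, Commun. Math. Phys. \textbf{125}, 113 (1989).
\bibitem{KMP} W. Kirsch, S.~A. Molchanov, and L.~A. Pastur, Funct. Anal. Appl. \textbf{24}, 176 (1990).
\bibitem{BEGG} C.~L. Baldwin, A. Ehrenberg, A.~Y. Guo, and A.~V. Gorshkov, PRX Quantum \textbf{4}, 020349 (2023).
\bibitem{Baldwin} C.~L. Baldwin, arXiv:2409.17242.
\bibitem{KCA} I.~H. Kim, A. Chandran, and D.~A. Abanin, arXiv:1412.3073.
\bibitem{Chandran} A. Chandran, I.~H. Kim, G. Vidal, and D.~A. Abanin, Phys. Rev. B \textbf{91}, 085425 (2015).
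\bibitem{Toniolo} D. Toniolo and S. Bose, arXiv:2408.02016.
\bibitem{NR} B. Nachtergaele and J. Reschke, arXiv:1906.10167.
\bibitem{Fan} K. Fan, Proc. Natl. Acad. Sci. U.S.A. \textbf{35}, 652 (1949).
\bibitem{DE} A. Dietlein and A. Elgart, arXiv:1712.03925.
\bibitem{Friesdorf} M. Friesdorf, A.~H. Werner, W. Brown, V.~B. Scholz, and J. Eisert, Phys. Rev. Lett. \textbf{114}, 170505 (2015).
\end{thebibliography}
\end{document}
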